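\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Maps}{\mathrm{Maps}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\CV}{\mathrm{CV}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\smallsetminus}

\begin{document}

\title[Big Outer space]{Outer space for groups of proper homotopy equivalences of graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

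\begin{abstract}
Algom-Kfir and Bestvina introduced the Polish group $\Maps(X)$ of proper homotopy equivalences of a locally finite graph $X$ as a big version of $\Out(F_n)$. We construct its Outer space $\CV(X)$, made of marked metric graphs of volume one. We prove that the action of $\Maps(X)$ is proper, that $\CV(X)$ and the fixed sets of all compact subgroups are contractible, and that $\CV(X)$ is a universal space for proper actions. When $X$ has infinite type, each of these fixed sets is homeomorphic to Hilbert space. The proof rests on an explicit formula for uncrossing weighted splittings, and it does not use the corresponding theorems for finite graphs.
\end{abstract}

\maketitle

\section{Introduction}

Much of the theory of $\Out(F_n)$ comes from its proper action on Culler and Vogtmann's Outer space, the contractible space of marked metric graphs of rank $n$ \cite{CV}. Algom-Kfir and Bestvina \cite{AB} attached to each connected locally finite graph $X$ the Polish group $\Maps(X)$ of proper homotopy classes of proper homotopy equivalences $X\to X$, and put it forward as the counterpart of a big mapping class group. The purpose of this paper is to give $\Maps(X)$ an Outer space.

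Throughout, $X$ is a connected locally finite graph which is not proper homotopy equivalent to a circle or to a tree with at most three ends. It has \emph{infinite type} if it has infinite rank or infinitely many ends.

\begin{defn}
A \emph{marked metric graph} is a connected locally finite graph $Y$ without valence one vertices, together with a positive length for each edge and a proper homotopy equivalence $h\colon X\to Y$. Vertices of valence two are ignored, so an attached ray is a single edge and has finite length. We identify $(Y,h)$ with $(Y',h')$ if some isometry $Y\to Y'$ carries $h$ to $h'$ up to proper homotopy. \emph{Outer space} $\CV(X)$ is the set of marked metric graphs whose edge lengths add up to $1$.
\end{defn}

An edge of a marked graph splits the end space of the universal cover $\tilde X$ into two clopen sets, well defined up to the deck group. These splittings let us compare edges of different graphs. The distance between two points of $\CV(X)$ is the sum, over all splittings, of the absolute difference of the two lengths, where an absent edge has length $0$. For finite $X$ we recover the classical Outer space, with separating edges allowed. The group $\Maps(X)$ acts isometrically by changing the marking.

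Since $\Maps(X)$ need not be locally compact, we spell out what is meant by properness. For a metrizable group $G$, a \emph{proper $G$-space} is a separable metric space $Z$ with a continuous isometric $G$-action, such that $(g_n)$ has a convergent subsequence whenever $(g_nz)$ converges for some $z\in Z$. Point stabilizers are then compact.

\begin{main}
\leavevmode
\begin{enumerate}[(1)]
\item $\CV(X)$ is a Polish space and a proper $\Maps(X)$-space. The stabilizer of a marked graph is its group of isometries.
\item For every compact subgroup $H<\Maps(X)$ the fixed set $\CV(X)^H$ is nonempty and contractible. In particular $\CV(X)$ is contractible. If $X$ has infinite type, then $\CV(X)^H$ is homeomorphic to $\ell^2$.
\item For every closed subgroup $G<\Maps(X)$, every proper $G$-space admits an equivariant map to $\CV(X)$, and this map is unique up to equivariant homotopy.
\end{enumerate}
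\end{main}

The word ``nonempty'' in (2) is the Nielsen Realization theorem, which is the main result of \cite{AB}. For finite graphs, contractibility is due to Culler--Vogtmann \cite{CV}, realization to Culler, Khramtsov and Zimmermann \cite{Cu,Kh,Zi}, and contractibility of fixed sets to Krsti\'c--Vogtmann and White \cite{KV,Wh}; see also \cite{HOP}. Our proof uses none of these theorems, and so reproves all of them. From \cite{AB} we take only basic facts about graphs and about the topology of $\Maps(X)$.

The closest earlier construction is Udall's. Following Hatcher \cite{Ha}, he defined an Outer space of finite weighted sphere systems when $X$ has finite positive rank, and showed that it is contractible \cite[Proposition 7.14]{Ud}. That space has no analog in infinite rank, where no finite sphere system has simply connected complement. Its point stabilizers also contain homeomorphism groups of clopen sets of ends, so in general they are not compact. For big mapping class groups, a space of marked hyperbolic structures was introduced by Tappu \cite{Ta}. For other work on $\Maps(X)$ see \cite{DHK,HKRSU,GILV}.

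The condition on volume is what makes the action proper. For example, a line with a loop at each integer and all edges of length $1$ is fixed by the infinite discrete group of translations. Still, the method also applies to graphs of arbitrary volume, and it shows that Nielsen realizations are always homotopically unique.

\begin{cor}\label{cor:all}
Give the set of all marked metric graphs the topology of pointwise convergence of edge lengths. For an arbitrary subgroup $H<\Maps(X)$, the subspace of graphs on which $H$ is realized by isometries is empty or contractible.
\end{cor}

This is a contractibility statement for deformation spaces of trees that need not be cocompact; compare \cite{Cl,GL} for finitely generated groups. As in finite rank, the Main Theorem also turns the rational cohomology of the group into that of a moduli space of graphs. Let $H^*_c(G;\Q)$ be the cohomology of the complex of locally constant cochains.

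\begin{cor}\label{cor:coh}
For every closed subgroup $G<\Maps(X)$ we have
$$H^*_c(G;\Q)\cong\check H^*(\CV(X)/G;\Q).$$
\end{cor}

\medskip
{\bf Plan of the paper.} Section \ref{s:cuts} sets up cuts, which are partitions of the end space of a tree into two clopen sets. In Section \ref{s:boundary} we describe marked graphs as weighted families of pairwise non-crossing cuts, and in Section \ref{s:topology} we prove that the action is proper.

Weighted families can be averaged, but an average of marked graphs contains cuts that cross. Section \ref{s:uncrossing} gives a formula that removes the crossings. A cut is charged for the weight that it crosses, and it loses weight when it can be split into two cheaper cuts. The reason that the survivors do not cross is the corner argument behind the structure trees of Dicks and Dunwoody \cite[Chapter II]{DD}, \cite{Du}, and counting crossings is an idea of Dunwoody and Kr\"on \cite{DK}. The new point is that the outcome depends continuously on the weights.

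For infinite graphs there is a second difficulty. The surviving cuts might describe a graph with vertices of infinite valence, or no graph at all. Lemma \ref{resolve} shows that a suitable small perturbation forces local finiteness in any prescribed finite region. In Section \ref{s:extension} we apply infinitely many such perturbations, equivariantly and in families, and obtain an extension theorem for equivariant maps into $\CV(X)$. Section \ref{s:proof} deduces the Main Theorem and the corollaries from it.

\section{Cuts and trees}\label{s:cuts}

From now on graphs are connected, locally finite and have no valence one vertices. Their \emph{vertices} are the points of valence at least $3$, and their \emph{edges} are the components of the complement of the vertices. An edge which is a ray is a \emph{leaf}. By \cite[Section 2 and Corollary 4.5]{AB} we may assume that $X$ is such a graph. Its universal cover has at least four ends.

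Fix a tree $T$ with at least four ends and let $E=\p T$. A \emph{side} is a nonempty proper clopen subset $A\subset E$, and the pair $\{A,A^c\}$ is a \emph{cut}. There are countably many of them. Two sides $A,B$, or their cuts, \emph{cross} if the four \emph{corners} $A\cap B$, $A\cap B^c$, $A^c\cap B$, $A^c\cap B^c$ are all nonempty. Each edge of $T$ determines a cut, whose sides we call \emph{half-trees}. Distinct edges give distinct cuts.

Let $\cP$ be a family of pairwise disjoint subsets of $E$, called \emph{blocks}. We do not require them to cover $E$. For a side $A$ put
$$\chi_\cP(A)=\begin{cases}0&\text{if $A$ or $A^c$ is contained in a block,}\\ 1&\text{otherwise.}\end{cases}$$
If $\cP$ is a cut $D$, then $\chi_D(A)=1$ means that $A$ crosses $D$.

A \emph{subtree} $S\subset T$ is a closed connected union of vertices and edges. Each edge outside $S$ with an endpoint in $S$ determines a half-tree pointing away from $S$, called a \emph{branch} at $S$. We write $\chi_S$ for the function given by the family of branches at $S$. A compact subtree $S$ \emph{carries} $A$ if $A$ is a union of branches at $S$. Every side has a carrier.

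\begin{lemma}\label{carrier}
Let $A$ be a side.
\begin{enumerate}[(i)]
\item If a subtree $S$ is disjoint from a carrier of $A$, then $\chi_S(A)=0$.
\item $A$ crosses only finitely many edges of $T$, and only finitely many translates of a given cut under $\mathrm{Aut}(T)$.
\item Either $A$ is a half-tree, or it has a carrier all of whose vertices $v$ satisfy $\chi_v(A)=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Consider the first edge of the path from $S$ to the carrier. One of its sides is a branch at $S$. The other lies in a single branch at the carrier, hence in $A$ or in $A^c$. So $A^c$ or $A$ lies in a branch at $S$.

(ii) An edge crossing $A$ lies in every carrier of $A$. By (i), cuts with disjoint carriers do not cross. Only finitely many subtrees of a given size meet a carrier of $A$, and each carries finitely many cuts.

(iii) Take a minimal carrier. If it is a vertex $v$ with $\chi_v(A)=0$, then $A$ or $A^c$ is a branch at $v$. Suppose it has at least two vertices. By minimality, the branches issuing from any one of its extremal vertices meet both $A$ and $A^c$. Hence each of its edges crosses $A$, and this forces $\chi_v(A)=1$ at both endpoints.
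\end{proof}

The next lemma is a version of Dunwoody's construction of a tree from a nested family \cite[Chapter II]{DD}.

\begin{lemma}\label{tree}
Let $\cA$ be a family of pairwise non-crossing sides which is closed under complements and is a basis for the topology of $E$. Then $\cA$ is the family of half-trees of a locally finite tree $T_\cA$ with $\p T_\cA=E$. This tree is unique up to a unique isomorphism inducing the identity on $E$.
\end{lemma}

\begin{proof}
Let $A\in\cA$ have more than one point. Two members of $\cA$ inside $A$ are disjoint, or one contains the other. By compactness $A=B_1\sqcup\dots\sqcup B_k$ with $B_i\in\cA$ and $k\ge2$, and $B_1$ may be any prescribed member properly contained in $A$. A member inside $A$ either lies in some $B_i$ or is a union of some of them. It follows that only finitely many members lie between $B_1$ and $A$. It also follows that the maximal members properly contained in $A$, its \emph{children}, form a finite partition of $A$.

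Start with an edge representing one cut $\{A_0,A_0^c\}$ from $\cA$. Whenever an edge has been constructed for $A$, attach at its outer endpoint one edge for each child of $A$. If $A$ is a point, make the edge a leaf instead. Every other cut from $\cA$ has exactly one side properly contained in $A_0$ or $A_0^c$, so it occurs exactly once. Since $\cA$ is a basis, the successive descendants containing a given point of $E$ shrink to that point. This identifies $E$ with the end space of the tree, and $\cA$ with its half-trees.

In any tree, two edges are adjacent exactly when a side of one is a child of a side of the other. This gives uniqueness.
\end{proof}

Now fix a subgroup $\Lambda<\mathrm{Aut}(T)$, which we also view inside $\Homeo(E)$. Let $\cS=\cS(\Lambda)$ be the set of $\Lambda$-orbits of cuts. The normalizer $N(\Lambda)$ of $\Lambda$ in $\Homeo(E)$ induces an action of $N(\Lambda)/\Lambda$ on $\cS$.

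\begin{defn}
A \emph{weight} is a function $x\colon\cS\to[0,\infty)$. We also regard it as a function on cuts and on sides, and we put $\cA_x=\{A: x(A)>0\}$. The weight is \emph{nested} if no two members of $\cA_x$ cross. It \emph{resolves} a side $A$ if $A$ is a union of members of $\cA_x$. It is \emph{complete} if it is nested and resolves every side. We write $\|\cdot\|$ for the norm of $\ell^1(\cS)$ and put
$$\cO(\Lambda)=\{x: x\text{ is a complete weight and }\|x\|=1\}.$$
\end{defn}

Being nested is a closed condition. Resolving a given side is an open condition, since by compactness the union can be taken finite. So $\cO(\Lambda)$ is a $G_\delta$ subset of $\ell^1(\cS)$, and hence a Polish space. A complete weight $x$ determines a tree $T_x=T_{\cA_x}$, with edge lengths given by $x$. Every homeomorphism of $E$ preserving $x$ acts on $T_x$ by an isometry.

\section{Relationship with the ends of the universal cover}\label{s:boundary}

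In this section and the next, $T=\tilde X$ and $\Lambda=F$ is the deck group. Note that \emph{$F$ acts freely on the set of cuts}. Indeed, by Lemma \ref{carrier} the stabilizer of a cut $\{A,A^c\}$ preserves either an edge or the finite nonempty set of vertices with $\chi_v(A)=1$. So it fixes a point of $T$.

\begin{prop}\label{boundary}
Let $Y$ be a graph. Passing to the map on ends induced by a lift gives a bijection between proper homotopy classes of proper homotopy equivalences $X\to Y$ and homeomorphisms $\p\tilde X\to\p\tilde Y$ that conjugate one deck group onto the other, taken modulo $F$. In particular $\Maps(X)\cong N(F)/F$.
\end{prop}

\begin{proof}
Suppose $f\colon X\to Y$ induces an isomorphism $\theta$ on fundamental groups. Then $f$ is proper if and only if its lift $\tilde f$ is. To see this, let $C\subset\tilde Y$ be compact, with image $\bar C\subset Y$. As $\theta$ is onto, $f^{-1}(\bar C)$ is the image of $\tilde f^{-1}(C)$, which gives one direction. Conversely, if $f$ is proper then $\tilde f^{-1}(C)\subset FL$ for a compact set $L$. As $\theta$ is injective, only finitely many of the sets $\tilde f(\gamma L)=\theta(\gamma)\tilde f(L)$ meet $C$. The same argument applies to homotopies, so the map in the statement is well defined.

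Suppose two proper equivariant maps $\tilde X\to\tilde Y$ induce the same homeomorphism on ends. The deck groups act faithfully on ends, so the two maps are equivariant for the same isomorphism. The straight line homotopy between them is then equivariant. It is proper, because as a point approaches an end, its two images approach a common end. This proves injectivity.

Let $\phi$ be a homeomorphism as in the statement. For each vertex $v$ of $\tilde X$ choose, equivariantly, three ends in different branches at $v$. Let $\tilde f(v)$ be the center of the tripod spanned by their images under $\phi$. Extend equivariantly, mapping compact edges to geodesics and a leaf $[v,\xi)$ homeomorphically onto the ray $[\tilde f(v),\phi(\xi))$. If $v$ lies beyond an edge, then at least two of its three ends lie in the corresponding half-tree $D$. So if $\phi(D)$ is contained in a half-tree of $\tilde Y$, then $\tilde f(v)$ lies beyond the edge defining that half-tree. It follows that $\phi$ extends $\tilde f$ continuously to the ends, so $\tilde f$ is proper. Apply the same construction to $\phi^{-1}$. By the previous paragraph, the two induced maps of graphs are proper homotopy inverses.
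\end{proof}

A marking $h\colon X\to Y$ therefore identifies $E$ with $\p\tilde Y$, up to $F$. The \emph{weight} of a marked metric graph assigns to the cut of each edge of $\tilde Y$ the length of that edge, and $0$ to all other cuts.

\begin{prop}\label{marked}
This is a $\Maps(X)$-equivariant bijection from marked metric graphs to complete weights, and it identifies $\CV(X)$ with $\cO(F)$. The stabilizer of $(Y,h)$ is the isometry group of $Y$.
\end{prop}

\begin{proof}
The weight of a marked graph is complete, and its norm is the sum of the edge lengths. Conversely, let $x$ be complete. An element of $F$ fixing a point of $T_x$ has a power that fixes a cut, and so is trivial. Thus $T_x$ is the universal cover of the metric graph $T_x/F$, and Proposition \ref{boundary} supplies a marking. The two constructions are mutually inverse by the uniqueness in Lemma \ref{tree} and the injectivity in Proposition \ref{boundary}. Finally, the elements of $N(F)$ that preserve $x$ are exactly the isometries of $T_x$ that normalize $F$, that is, the lifts of isometries of $T_x/F$.
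\end{proof}

\section{Topology}\label{s:topology}

Give $\Homeo(E)$ the compact-open topology. It is a Polish group, and the topology is that of pointwise convergence on the set of sides. Since $F$ acts freely on cuts, it is discrete. So $N(F)$ is closed and $N(F)/F$ is a Polish group.

\begin{prop}\label{topiso}
The isomorphism $\Maps(X)\to N(F)/F$ is a homeomorphism. In particular, the elements of $\cS$ have open stabilizers in $\Maps(X)$.
\end{prop}

\begin{proof}
We use two facts from \cite[Section 4]{AB}. First, $\Maps(X)$ is Polish. Second, for every finite subgraph $K$ of a subdivision of $X$, the identity has a neighborhood $U_K$ whose elements have representatives that fix $K$ pointwise and preserve its complementary components.

Given finitely many sides, take a common carrier $S$, and choose $K$ whose interior contains the image of $S$. Let $f$ be such a representative of an element of $U_K$, and let $\tilde f$ be the lift which is the identity near $S$. If $p$ is close to $S$, then $\tilde f^{-1}(p)\subset Fp$. Since $f$ is injective on $\pi_1$, in fact $\tilde f^{-1}(p)=\{p\}$. Applying this to points on the edges leaving $S$, we see that $\tilde f$ preserves each branch at $S$, and hence the given sides. So the isomorphism is continuous. A continuous bijective homomorphism of Polish groups is a homeomorphism \cite[9.10 and 15.1]{Ke}.
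\end{proof}

\begin{prop}\label{proper}
$\CV(X)$ is a proper $\Maps(X)$-space.
\end{prop}

\begin{proof}
The action on $\ell^1(\cS)$ is isometric, and it is continuous by Proposition \ref{topiso}. Suppose $g_nx\to y$ in $\CV(X)$. Then $y(g_ns)\to x(s)$ for every $s\in\cS$. So for each $A\in\cA_x$ and all large $n$, every lift of $g_n$ to $N(F)$ sends $A$ into $\cA_y$.

Fix $A_0\in\cA_x$. Only finitely many elements of $\cS$ have $y$-weight greater than $x(A_0)/2$. After passing to a subsequence we can therefore choose lifts $\tilde g_n$ for which $\tilde g_nA_0=B_0\in\cA_y$ is constant.

Let $A\in\cA_x$. There is a partition of $E$ into $k\geq 3$ half-trees of $T_x$ which includes one of $A_0,A_0^c$ and one of $A,A^c$. For large $n$ its image is a partition into $k$ half-trees of $T_y$. These are the branches at a compact subtree with at most $k-2$ vertices, one of which is an endpoint of the edge of $B_0$. There are finitely many such subtrees, so $\tilde g_nA$ takes finitely many values. Every side is a finite union of members of $\cA_x$, so the same is true for every side $A$.

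Since $g_n^{-1}y\to x$, the same argument applies to $\tilde g_n^{-1}$. A diagonal subsequence of $(\tilde g_n)$ now converges in $\Homeo(E)$, and its limit lies in the closed subgroup $N(F)$.
\end{proof}

\section{Uncrossing}\label{s:uncrossing}

We return to an arbitrary tree $T$ with at least four ends and an arbitrary subgroup $\Lambda<\mathrm{Aut}(T)$.

\subsection{Submodular functions}

Call a function $b$ on cuts \emph{submodular} if
$$b(A\cap B)+b(A^c\cap B^c)\le b(A)+b(B)\quad\text{whenever $A$ and $B$ cross.}$$
Replacing $B$ by $B^c$ gives the same bound for the other pair of opposite corners.

\begin{lemma}\label{chi}
Every $\chi_\cP$ is submodular.
\end{lemma}

\begin{proof}
There is nothing to prove if $\chi_\cP(A)=\chi_\cP(B)=1$. Otherwise, after interchanging $A$ and $B$ or complementing both, we may assume that $A$ lies in a block $P$. Then $\chi_\cP(A\cap B)=0$. If also $\chi_\cP(B)=0$, then $B$ or $B^c$ lies in a block. This block meets $A$, so it is $P$. Hence $A\cup B\subset P$ or $A^c\cap B^c\subset P$, and in both cases $\chi_\cP(A^c\cap B^c)=0$.
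\end{proof}

For a finitely supported weight $m$, define its \emph{crossing function}
$$c_m(A)=\sum_D m(D)\chi_D(A),$$
where $D$ runs over all cuts. The sum is finite by Lemma \ref{carrier}(ii), and $c_m$ is a weight that depends linearly on $m$. Suppose $A$ and $B$ cross. The cut of $A$ crosses $B$ but none of the corners, and likewise for the cut of $B$. So Lemma \ref{chi} improves to
\begin{equation}\label{margin}
c_m(A\cap B)+c_m(A^c\cap B^c)\le c_m(A)+c_m(B)-m(A)-m(B).
\end{equation}

\subsection{The formula}

Let $b$ be a submodular weight, $m$ a finitely supported weight, and $L>0$. Put $c=b+c_m$. A \emph{decomposition} of $A$ is a pair of disjoint sides $A_1,A_2$ whose union is $A$ or $A^c$. Call $A$ \emph{irreducible} if it has no decomposition with both $c(A_1)<c(A)$ and $c(A_2)<c(A)$. Define a weight $r=r(b,m,L)$ by
\begin{equation}\label{formula}
\begin{aligned}
\kappa(A)&=\min\Big\{L,\ c(A),\ \inf_{A_1,A_2}\max\{c(A_1),c(A_2)\}\Big\},\\
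r(A)&=\max\{0,\ m(A)-c(A)+\kappa(A)\},
\end{aligned}
\end{equation}
where the infimum is over the decompositions of $A$.

\begin{lemma}\label{uncross}
The weight $r$ is nested, and $m-c\le r\le m$. If $A$ is irreducible and $c(A)<L$, then $r(A)=m(A)$.
\end{lemma}

\begin{proof}
Only the first claim needs an argument. Suppose $A,B\in\cA_r$ cross. Put $\alpha=c(A)-m(A)$ and $\beta=c(B)-m(B)$, and assume $\alpha\le\beta$. Since $r(A)>0$, every decomposition of $A$ has a piece with $c>\alpha$. Similarly every decomposition of $B$ has a piece with $c>\beta$. By \eqref{margin}, the values of $c$ on two opposite corners add up to at most $\alpha+\beta$.

One of the two corners inside $B$ has $c>\beta$. Replacing $A$ by $A^c$ if necessary, we have $c(A\cap B)>\beta$, and so $c(A^c\cap B^c)<\alpha\le\beta$. The other corner inside $B^c$ must then satisfy $c(A\cap B^c)>\beta$, and so $c(A^c\cap B)<\alpha$. Thus $A^c$ is the union of two corners with $c<\alpha$, a contradiction.
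\end{proof}

\subsection{Perturbations}

To control which cuts survive, we need $c$ to be large outside a finite set, and $m$ to be positive on that set.

\begin{defn}
Let $\Sigma\subset\cS$ be finite and $0<t<1$. A \emph{$(\Sigma,t)$-perturbation} is a pair $(b,m)$, consisting of a submodular weight $b$ and a finitely supported weight $m$, such that
\begin{enumerate}[(P1)]
\item the set $\{s\in\cS: b(s)<1/t\}$ is finite and $m$ is positive on it;
\item $\|m\|<t$, and $b+c_m<t$ on $\Sigma$.
\end{enumerate}
\end{defn}

Note that $m$ is then positive on $\Sigma$.

\begin{lemma}\label{barrier}
For all $\Sigma$ and $t$ there is a $(\Sigma,t)$-perturbation which is fixed by the pointwise stabilizer in $N(\Lambda)/\Lambda$ of some finite subset of $\cS$.
\end{lemma}

\begin{proof}
Choose carriers for representatives of the elements of $\Sigma$. Let $K$ be a nonempty finite union of $\Lambda$-orbits of edges that contains every edge with an endpoint in one of these carriers. Deleting the edges of $K$ breaks $T$ into subtrees, which we call \emph{pieces}. For $\delta>0$ set
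$$b=\delta\sum_{S\text{ compact}}\chi_S+\frac1t\sum_{S\text{ not compact}}\chi_S,$$
where $S$ runs over the pieces. By Lemmas \ref{carrier}(i) and \ref{chi}, this is a submodular weight. The pieces that meet the chosen carriers are single vertices, so $b<t$ on $\Sigma$ if $\delta$ is small.

Every piece is adjacent to an edge of $K$, so there are finitely many orbits of pieces. Suppose $b(A)<1/t$. Then $\chi_S(A)=1$ for at most $1/(\delta t)$ pieces $S$, all of them compact. There are two cases.

If $A$ is a half-tree, its edge lies in $K$ or in a piece $S$. In the latter case $\chi_S(A)=1$: each side of the edge either meets two branches at a vertex of $S$, or is the end of a leaf in $S$ and lies in no branch at $S$. So $S$ is compact.

If $A$ is not a half-tree, take a carrier as in Lemma \ref{carrier}(iii). A piece $S$ containing a vertex $v$ of this carrier has $\chi_S(A)\ge\chi_v(A)=1$. So the carrier has bounded size and its vertices lie in compact pieces.

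In both cases there are finitely many possibilities for the orbit of $A$. Let $m$ be a small positive multiple of the indicator function of $\{b<1/t\}$. Then (P1) and (P2) hold.

It remains to see that $b$, and hence $m$, is determined by the cuts of the edges in $K$. The families of branches at pieces are obtained as follows: take a side $A$ of an edge of $K$ such that $A^c$ is not a point, together with the maximal sides of edges of $K$ properly contained in $A^c$. A piece is compact exactly when its branches cover $E$.
\end{proof}

The next lemma is what will make our limiting trees locally finite.

\begin{lemma}\label{resolve}
Let $\cP$ be a partition of $E$ into finitely many sides, at least four in number. Let $\Sigma_0\subset\cS$ be finite and $0<\delta<1$. Then there are a finite set $\Sigma\subset\cS$ and $t_0>0$ with the following property. Suppose that $w\le1/\delta$ is a weight supported in $\Sigma_0$, and that $w\ge\delta$ on every side which is a union of blocks of $\cP$. Suppose that $t\le t_0$ and that $(b,m)$ is a $(\Sigma,t)$-perturbation. Then $r(b,w+m,1/t)$ resolves every block of $\cP$.
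\end{lemma}

\begin{proof}
Let $S$ carry all blocks of $\cP$. Let $K_0$ be the set of edges of $T$ that cross a cut whose orbit is in $\Sigma_0$. Let $K$ consist of $K_0$, the edges adjacent to edges of $K_0$, and the $\Lambda$-translates of the edges with an endpoint in $S$. By Lemma \ref{carrier}(ii), the cuts of the edges in $K$ form a finite set $\Sigma$ of orbits. Choose $t_0\le\delta$ so that $c_w<1/t_0-1$ on $\Sigma$ for all $w$ as in the statement.

Put $c=c_w+b+c_m$. Then $c<1/t$ on $\Sigma$. By (P1), $c$ takes finitely many values below $1/t$. By (P1) and Lemma \ref{uncross}, every irreducible side with $c<1/t$ has positive weight in $r(b,w+m,1/t)$. So, given $\xi\in E$, it suffices to find such a side that contains $\xi$ and lies in a block.

Let $e_1,e_2,\dots$ be the edges of the ray from $S$ to $\xi$, and let $D_k$ be the side of $e_k$ containing $\xi$. Note that $e_1\in K$ and that $D_1$ lies in a block.

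\smallskip
{\bf Case 1.} \emph{Some $e_k$ lies in $K\sm K_0$.} Then $c_w(D_k)=0$, so $c(D_k)<t\le\delta$.

We first observe that $c(B)<\delta$ implies $\chi_\cP(B)=0$. Otherwise $B$ meets two distinct blocks $P,P'$, and $B^c$ meets two distinct blocks $Q,Q'$. Some union of blocks contains exactly one of $P,P'$ and exactly one of $Q,Q'$. This union crosses $B$, so $c_w(B)\ge\delta$.

Among the sides that contain $\xi$ and lie in a block, choose $D$ with $c(D)$ minimal. Thus $c(D)<\delta$. Suppose $A_1,A_2$ is a decomposition of $D$ with $c(A_i)<c(D)$ for $i=1,2$. If $A_1\sqcup A_2=D$, then the piece containing $\xi$ contradicts minimality. So $E=D\sqcup A_1\sqcup A_2$. As there are at least four blocks, one of the pieces, say $A_1$, does not lie in a block. Since $\chi_\cP(A_1)=0$, the side $A_1^c\supset D$ does lie in a block, and this again contradicts minimality. Hence $D$ is irreducible.

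\smallskip
{\bf Case 2.} \emph{No $e_k$ lies in $K\sm K_0$.} By induction all $e_k$ lie in $K_0$. A leaf crosses nothing, so the sequence of edges is infinite.

By induction on the value of $c$, each side with $c<1/t$ is a Boolean combination of finitely many irreducible sides with $c<1/t$. Apply this to the edges of $K$. They form finitely many orbits, so there is $R$ such that the irreducible sides used for any $e\in K$ have carriers within $R$ edges of $e$.

Take $k>R+2$ and a point $\eta\in D_1^c$. The side $D_k$ contains $\xi$ and not $\eta$. So one of the irreducible sides used for $e_k$, after complementing it if necessary, contains $\xi$ and not $\eta$. Call it $B$. Its carrier lies beyond $e_1$, so $D_1^c$ is contained in a single branch at that carrier. Therefore $D_1^c\subset B^c$, that is, $\xi\in B\subset D_1$.
\end{proof}

\section{The extension theorem}\label{s:extension}

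Let $T$ and $\Lambda$ be as in Section \ref{s:uncrossing}. Let $G$ be a metrizable group with a homomorphism to $N(\Lambda)/\Lambda$, such that every element of $\cS$ has open stabilizer in $G$. In this section we prove the following.

\begin{thm}\label{extension}
Let $Z$ be a proper $G$-space and let $C\subset Z$ be a closed invariant subset, possibly empty. Every continuous equivariant map $f\colon C\to\cO(\Lambda)$ extends to a continuous equivariant map $Z\to\cO(\Lambda)$.
\end{thm}

\subsection{Equivariant choices}

Let $Z$ be a proper $G$-space. Its orbits are closed, so $Z/G$ is a metric space. If $W$ is an open subgroup containing the stabilizer $G_z$, then every sufficiently small ball $B$ about $z$ satisfies
\begin{equation}\label{tube}
gB\cap B\ne\emptyset\ \Longrightarrow\ g\in W.
\end{equation}
Otherwise there would be $g_n\notin W$ with $g_nz\to z$, and a subsequence would converge to an element of $G_z\sm W$.

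The following is an equivariant form of Browder's selection argument \cite{Br}.

\begin{lemma}\label{select}
Let $G$ act linearly on a real vector space. For each $z\in Z$ let $\Phi(z)$ be a nonempty convex set of vectors with open stabilizers. Assume that $\Phi(gz)=g\Phi(z)$, and that $\{z:v\in\Phi(z)\}$ is open for every vector $v$. Then there is an equivariant map $z\mapsto v_z\in\Phi(z)$ which, near each point, is a convex combination with continuous coefficients of finitely many fixed vectors from $\bigcup_z\Phi(z)$.
\end{lemma}

\begin{proof}
Fix $z$. A vector in $\Phi(z)$ has a finite orbit under the compact group $G_z$. Let $v\in\Phi(z)$ be the mean of this orbit. Its stabilizer $W$ is open and contains $G_z$. Choose a ball $B$ about $z$ satisfying \eqref{tube}, such that $v\in\Phi(z')$ for all $z'\in B$. Sending $gB$ to $gv$ defines a locally constant equivariant selection over $GB$. Combine these selections using a locally finite partition of unity on $Z/G$.
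\end{proof}

Say that a statement $P(z,t)$ \emph{holds locally for small $t$} if every point has a neighborhood $U$ and a number $t_0>0$ such that $P(z,t)$ holds for all $z\in U$ and $0<t\le t_0$. If such a statement is $G$-invariant, then Lemma \ref{select}, applied to intervals of admissible $t_0$, gives an invariant continuous function $t\colon Z\to(0,1)$ such that $P(z,t(z))$ holds for all $z$. We refer to this as \emph{choosing a scale}.

\begin{lemma}\label{omega}
There is a continuous equivariant map $z\mapsto\omega_z\in\ell^1(\cS)$ with $\omega_z(s)>0$ for all $z$ and $s$.
\end{lemma}

\begin{proof}
Fix $z_0$ and $s$. The set $O=G_{z_0}s$ is finite, and its stabilizer $W$ is open and contains $G_{z_0}$. Take a ball $B$ about $z_0$, of radius $2\rho\le1$, satisfying \eqref{tube}. Send $z\in gB$ to $\max\{0,\rho-d(z,Gz_0)\}$ times the uniform probability vector on $gO$, and send the rest of $Z$ to $0$. This map is continuous and equivariant. Its values have norm at most $1$, and their $s$-coordinate is positive near $z_0$. Since $Z$ is separable and $\cS$ is countable, there is a sequence of such maps with one of them positive at each pair $(z,s)$. Add them with coefficients $2^{-k}$.
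\end{proof}

Fix such an $\omega$ and put $\Sigma_t(z)=\{s:\omega_z(s)\ge t\}$. These finite sets depend equivariantly on $z$, and they have two properties that we use repeatedly:
\begin{itemize}
\item $\Sigma_{t'}(z')\subset\Sigma_t(z)$ for all $(z',t')$ close to $(z,t)$;
\item for a fixed finite set $\Sigma$, the inclusion $\Sigma\subset\Sigma_t(z)$ holds locally for small $t$.
\end{itemize}

Call a family of weights $(u_z)_{z\in Z}$ \emph{tame} if it is equivariant and continuous, and if near each point of $Z$ its supports lie in one finite set.

\begin{lemma}\label{family}
Let $t\colon Z\to(0,1)$ be invariant and continuous. There is a family of $(\Sigma_{t(z)}(z),t(z))$-perturbations $(b_z,m_z)$ such that $m$ is tame, and such that for every tame family $w$ the family $r(b_z,w_z+m_z,1/t(z))$ is tame.
\end{lemma}

\begin{proof}
Let $\Phi(z)$ be the set of pairs $(\beta,m)$ with open stabilizer for which $(\beta/t(z),m)$ is a $(\Sigma_{t(z)}(z),t(z))$-perturbation. It is nonempty by Lemma \ref{barrier}. Condition (P1) says that $\{\beta<1\}$ is finite and that $m$ is positive on it. This does not depend on $z$, and it is preserved by convex combinations. Condition (P2) is convex in $(\beta,m)$ and open in $z$. So Lemma \ref{select} gives a selection $(\beta_z,m_z)$, and we put $b_z=\beta_z/t(z)$.

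Each coordinate of $c_z=b_z+c_{w_z+m_z}$ is continuous in $z$. Near any point there is a fixed finite set outside of which $c_z\ge1/t(z)$. So in \eqref{formula}, with $L=1/t(z)$, each value $\kappa(A)$ is locally the minimum of finitely many continuous functions of $z$. Hence each coordinate of $r$ is continuous. Finally, $r\le w_z+m_z$, and the formula is equivariant.
\end{proof}

\subsection{Approximation by complete weights}

For a finitely supported weight $u$ and a summable weight $x$, put
$$\Delta(u,x)=\sum_{s\in\cS}\operatorname{dist}\big(x(s),\,[u(s)-c_u(s),\,u(s)]\big).$$
This is $1$-Lipschitz in $x$. If $u$ is nested then $c_u$ vanishes on $\supp u$, and so $\Delta(u,x)=\|u-x\|$.

\begin{lemma}\label{step}
Let $u$ be tame, let $\eps\colon Z\to(0,\infty)$ be invariant and continuous, and let $n\ge1$. There is a tame family $x$ of nested weights such that $\Delta(u_z,x_z)<\eps(z)$ and $x_z$ resolves every side representing an element of $\Sigma_{1/n}(z)$.
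\end{lemma}

\begin{proof}
Call these sides \emph{required} at $z$. They form finitely many $\Lambda$-orbits. The following two statements are $G$-invariant and hold locally for small $t$.
\begin{enumerate}[(a)]
\item $\supp u_z\subset\Sigma_t(z)$ and $(|\supp u_z|+1)\,t<\eps(z)/2$.
\item Each side required at $z$ is a union of blocks of a finite partition $\cP$ of $E$ into at least four sides, such that every side which is a union of blocks of $\cP$ represents an element of $\Sigma_t(z)$.
\end{enumerate}
Choose a scale $t_1$ for (a) and (b). Let $(b^1,m^1)$ be given by Lemma \ref{family} for $t_1$, and put $w=u+m^1$. Then $w_z$ is positive on $\Sigma_{t_1(z)}(z)$. Now consider a third $G$-invariant statement.
\begin{enumerate}[(a)]
\item[(c)] For every $(\Sigma_t(z),t)$-perturbation $(b,m)$, the weight $r(b,w_z+m,1/t)$ resolves all sides required at $z$.
\end{enumerate}
This also holds locally for small $t$. Indeed, fix $z_0$, and take partitions as in (b) for orbit representatives of the sides required at $z_0$. For $z$ near $z_0$, every side required at $z$ is required at $z_0$. Since $w$ is tame, for such $z$ the weights $w_z$ satisfy the hypotheses of Lemma \ref{resolve} for each of these partitions, with one choice of $\Sigma_0$ and $\delta$. The finite sets provided by that lemma lie in $\Sigma_t(z)$ when $z$ is near $z_0$ and $t$ is small.

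Choose a scale $t_2$ for (a) and (c). Let $(b^2,m^2)$ be given by Lemma \ref{family} for $t_2$, and put
$$x_z=r\big(b^2_z,\ w_z+m^2_z,\ 1/t_2(z)\big).$$
This family is tame and nested, and it resolves the required sides. By Lemma \ref{uncross} and (P2), suppressing $z$, we have
$$x\le u+m^1+m^2\ \text{ on }\cS,\qquad x\ge u-c_u-t_1-t_2\ \text{ on }\supp u.$$
Hence $\Delta(u,x)\le(|\supp u|+1)(t_1+t_2)<\eps$.
\end{proof}

\begin{prop}\label{approx}
Let $u$ and $\eps$ be as in Lemma \ref{step}. There is a continuous equivariant map $z\mapsto x_z\in\ell^1(\cS)$ such that every $x_z$ is a complete weight and $\Delta(u_z,x_z)<\eps(z)$.
\end{prop}

\begin{proof}
We construct tame families $x^n$ of nested weights such that $x^n_z$ resolves the sides representing elements of $\Sigma_{1/n}(z)$. Lemma \ref{step} gives $x^1$ with $\Delta(u,x^1)<\eps/2$.

Suppose $x^n$ has been constructed. Consider the statement that each side representing an element of $\Sigma_{1/n}(z)$ is a union of sides on which $x^n_z>t$. The unions can be taken finite, so this holds locally for small $t$. Choose a scale $\rho_n$ for it. Apply Lemma \ref{step} to $x^n$ to obtain $x^{n+1}$ with
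$$\|x^{n+1}_z-x^n_z\|<2^{-n-1}\min\{\eps(z),\rho_1(z),\dots,\rho_n(z)\}.$$
The sequence converges uniformly to a continuous equivariant family $x$ of nested weights, and $\Delta(u,x)<\eps$. Moreover $\|x_z-x_z^n\|<\rho_n(z)$, so $x_z$ still resolves the sides representing elements of $\Sigma_{1/n}(z)$. These sets exhaust $\cS$, so $x_z$ is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{extension}]
If $C$ is empty, apply Proposition \ref{approx} to $u=0$ and divide by the norm.

Otherwise we begin as in Dugundji's extension theorem \cite{Dug}. For $z\in Z\sm C$ put $\eps(z)=d(z,C)$. Let $\Phi(z)$ be the convex hull of the finitely supported weights $v$ for which there is $a\in C$ with
$$d(z,a)<2\eps(z),\qquad v\le f(a),\qquad \|f(a)-v\|<\eps(z).$$
Lemma \ref{select}, applied to the proper $G$-space $Z\sm C$, gives a tame family $u_z\in\Phi(z)$. Let $x_z$ be given by Proposition \ref{approx} for $u$ and $\eps$.

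Suppose $z\in Z\sm C$ tends to $a_0\in C$. The points $a$ that occur in the definition of $\Phi(z)$ satisfy $d(a,a_0)<3d(z,a_0)$, so $u_z\to f(a_0)$. Let $s\in\supp f(a_0)$. For $a$ near $a_0$, the element $s$ is in the support of the nested weight $f(a)$. So $c_v(s)=0$ for every finitely supported weight $v\le f(a)$. By linearity, $c_{u_z}(s)=0$ when $z$ is close to $a_0$.

Since $\Delta(u_z,x_z)\to0$, it follows that $x_z(s)\to f(a_0)(s)$ for each $s\in\supp f(a_0)$, and that the positive part of $x_z-f(a_0)$ tends to $0$ in norm. The negative part is bounded by $f(a_0)$, so it tends to $0$ by dominated convergence. Thus $x_z\to f(a_0)$, and $z\mapsto x_z/\|x_z\|$ is the required extension.
\end{proof}

\section{Proof of Main Theorem and its corollaries}\label{s:proof}

Part (1) of the Main Theorem is contained in Propositions \ref{marked} and \ref{proper}. By Proposition \ref{topiso}, Theorem \ref{extension} applies to $\cO(F)=\CV(X)$ and any closed subgroup $G<\Maps(X)$. Applying it to the pairs $(Z,\emptyset)$ and $(Z\times[0,1],Z\times\{0,1\})$ proves part (3).

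Let $H$ be compact and put $M=\CV(X)^H$. Any separable metric space with the trivial action is a proper $H$-space, and equivariant maps from it to $\CV(X)$ are the same as maps to $M$. So Theorem \ref{extension} says that $M$ is nonempty and is an absolute extensor for separable metric spaces. In particular $M$ is a contractible absolute retract. It is closed in $\CV(X)$, and so it is Polish. It remains to identify $M$ when $X$ has infinite type. Let $I^\infty$ denote the Hilbert cube.

\begin{thm}[Toru\'nczyk \cite{To}]
A Polish absolute retract $M$ is homeomorphic to $\ell^2$ if, for every open cover $\mathcal U$ of $M$, every map $f\colon\N\times I^\infty\to M$ is $\mathcal U$-close to a map $g$ for which the sets $g(\{n\}\times I^\infty)$ form a discrete family.
\end{thm}

Given $\mathcal U$ and $f$, choose a $1$-Lipschitz function $\eps\colon M\to(0,1)$ such that the ball of radius $\eps(y)$ about each $y$ lies in a member of $\mathcal U$. Let $\Sigma_1\subset\Sigma_2\subset\cdots$ be an exhaustion of $\cS$ by finite $H$-invariant sets, to be specified below.

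Since $X$ has infinite type, every marked graph has infinitely many edges. So for $y\in M$ we may restrict $y$ to $\cS\sm\Sigma_n$ and rescale to get a weight $y^{(n)}$ of norm $1$. Define
$$g(n,q)=\Big(1-\frac{\eps(y)}8\Big)y+\frac{\eps(y)}8\,y^{(n)},\qquad y=f(n,q).$$
This weight is $H$-invariant and has the same support as $y$, so it lies in $M$. It is within $\eps(y)/4$ of $y$. Hence $g$ is $\mathcal U$-close to $f$, and $\eps(g(n,q))\le5\eps(y)/4$. It follows that $g(\{n\}\times I^\infty)$ is contained in
$$C_n=\Big\{y\in M:\sum_{s\notin\Sigma_n}y(s)\ge\eps(y)/10\Big\}.$$
The sets $C_n$ are closed and decreasing, with empty intersection. So the compact sets $g(\{n\}\times I^\infty)$ form a locally finite family. By compactness we can choose $\Sigma_n$ inductively so large that $C_n$ misses $g(\{k\}\times I^\infty)$ for all $k<n$. The family is then disjoint as well, and hence discrete. This completes the proof of the Main Theorem.

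\begin{proof}[Proof of Corollary \ref{cor:all}]
Suppose $H$ fixes a complete weight $y$. Let $\Lambda<N(F)$ be the preimage of $H$. It acts on the tree $T_y$, so we may use this tree and this group in Theorem \ref{extension}. Taking $G$ trivial shows that $\cO(\Lambda)$ is contractible.

By Proposition \ref{marked}, the space $R$ of realizations of $H$ is the space of all complete weights on $\cS(\Lambda)$, with pointwise convergence. Fix a positive summable function $\eta$ on $\cS(\Lambda)$. For $x\in R$, let $\psi(x)$ be $\eta x/(1+x)$ rescaled to have norm $1$. By dominated convergence, $\psi\colon R\to\cO(\Lambda)$ is continuous. The weights $x$ and $\psi(x)$ have the same support, so the segment between them lies in $R$. Thus the identity of $R$ is homotopic to a map that factors through $\cO(\Lambda)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:coh}]
Write $Z=\CV(X)$, and use sheaf cohomology with constant coefficients $\Q$. Let $W<G$ be a closed subgroup and $B\subset Z$ a $W$-invariant open set. Let $H^*_W(B)$ be the cohomology of the simplicial space $W^\bullet\times B$ associated with the action. It is the abutment of a spectral sequence with $E_1^{pq}=H^q(W^p\times B)$; see \cite[Section 5]{De}.

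The space $W^p$ is separable, metrizable and zero-dimensional. So its cohomology is concentrated in degree $0$, where it consists of the locally constant functions. As $Z$ is contractible, homotopy invariance gives $H^*_G(Z)=H^*_c(G;\Q)$. By the Leray spectral sequence of the map to $Z/G$, it suffices to show that
$$\varinjlim_V H^*_G(V)=\Q,\quad\text{concentrated in degree }0,$$
where $V$ runs over the invariant open neighborhoods of an orbit $Gz$.

The group $G$ has a basis of open subgroups at the identity, and these can be taken to be normalized by the compact group $G_z$. So $G_z$ has a decreasing neighborhood basis of open subgroups $W_n$. By \eqref{tube} there are $W_n$-invariant open sets $B_n$, forming a decreasing neighborhood basis of $z$, with $GB_n=G\times_{W_n}B_n$. Hence $H^*_G(GB_n)=H^*_{W_n}(B_n)$.

Since $Z$ is an absolute retract it is locally contractible. After passing to a subsequence, each $B_{n+1}$ contracts to $z$ within $B_n$. The projections therefore induce isomorphisms
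$$\varinjlim H^q(W_n^p\times B_n)\cong\varinjlim H^q(W_n^p)\cong H^q(G_z^p),$$
the second by compactness of $G_z$. It follows that $\varinjlim H^*_{W_n}(B_n)=H^*_c(G_z;\Q)$. This is $\Q$, concentrated in degree $0$, because $G_z$ is profinite. Finally, sheaf cohomology agrees with \v Cech cohomology on the metric space $Z/G$.
\end{proof}

\end{document}
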